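# Linear programming and k-total reward games in quasi-polynomially many steps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that solves any linear program with real coefficients and N variables and constraints using N^{O(log N)} arithmetic operations and comparisons. The bound does not depend on the coefficients. This is the quasi-polynomial version of Smale's ninth problem. The same recursion approximates fixed points of monotone contractions, and solves k-total reward games for all k simultaneously, in quasi-polynomial time.

## 1. Introduction

Boros, Elbassioni, Gurvich and Makino [BEGM] end their paper on k-total reward games with the question of complexity. These games contain mean payoff games, and their algorithm is only pseudo-polynomial for fixed k.

Mean payoff games are equivalent to tropical linear feasibility (Akian–Gaubert–Guterman, 2012). They can be viewed as linear programs whose coefficients have vastly different magnitudes (Schewe, 2009; Allamigeon–Benchimol–Gaubert–Joswig, 2014). The general form of the question is therefore how fast linear inequalities can be solved *regardless of the magnitudes of their coefficients*. Smale's ninth problem (1998) asks for a polynomial bound.

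### Previous results

For linear programs with N variables and constraints in total, the best results I know are the following.

- The polynomial algorithms of Khachiyan (1979), Karmarkar (1984) and their successors use a number of operations that grows with the bit length.
- The bounds of Tardos (1986), Vavasis–Ye (1996) and Dadush–Huiberts–Natura–Végh (2020) depend on the entries or the conditioning of the constraint matrix.
- Strongly polynomial algorithms exist for special classes, such as two nonzero entries per row or column (Dadush–Koh–Natura–Olver–Végh, 2024).
- General bounds depending only on N are 2^{Õ(√N)} with randomization (Kalai, 1992; Matoušek–Sharir–Welzl, 1996; Hansen–Zwick, 2015). Deterministic bounds are exponential (see Chazelle–Matoušek, 1996; Chan, 2018).

### Results

We use the model of Smale's problem. An *operation* is +, −, ×, ÷ or a comparison of real numbers. Roots, logarithms and rounding are not available.

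**Theorem 1 (main result).** There is a deterministic algorithm that, given a real linear program with N variables and constraints in total, finds an optimal solution or reports infeasibility or unboundedness in N^{O(log N)} operations. For rational input, given by numerators and denominators, one can also ensure that all intermediate numbers have bit length polynomial in the input length.

Throughout, ‖·‖ is the maximum norm, log is to base 2, and n ≥ 2.

**Theorem 2.** Let F: ℝⁿ → ℝⁿ be order-preserving and a γ-contraction for ‖·‖, with fixed point x\*. Given γ < 1, a bound b ≥ ‖x\*‖ and 0 < δ ≤ b, put ℓ = 2 + log(b/(δ(1−γ))). A point within δ of x\* can be found with (nℓ)^{O(log n)} bit operations and evaluations of F, at points with O(ℓ)-bit coordinates.

For comparison, Batziou–Fearnley–Gordon–Mehta–Savani (2025) obtain an exponent of about n/3, and I recall later preprints with exponent Õ(√n). Chen–Li–Yannakakis (2024) use polynomially many evaluations, but not polynomial time.

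**Corollary 3.** Consider a BW-game with n positions and integer rewards of absolute value at most W, where W ≥ 2. In time (n log W)^{O(log n)} one can find a pair of pure stationary strategies that is a k-total saddle point for every k and every initial position.

Theorem 2 also applies to Shapley's discounted stochastic games with simultaneous moves. Their value operator is a monotone contraction that can be evaluated in polynomial time. So their values can be approximated in time quasi-polynomial in the input length and log(1/δ), with the discount factor written in binary.

I do not obtain polynomial bounds, so Smale's problem itself is not settled here.

### Credit and novelty

I had no access to the literature, and attributions other than [BEGM] are from memory.

Recursion with many reduced-precision calls and one full-precision call is due to Parys (2019), following the quasi-polynomial parity game algorithm of Calude–Jain–Khoussainov–Li–Stephan (2017). I also have an unverified recollection of a 2026 announcement, I believe by OpenAI, of quasi-polynomial algorithms for mean payoff and turn-based stochastic games, using two passes and two vectors of vertex weights. Section 2 should be regarded as an abstract form of that idea. I claim no priority for the idea or for quasi-polynomial bounds on turn-based games, and I prove everything that is needed from it.

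The principal new result is Theorem 1. Its proof has three further ingredients:

1. A local oracle turns an arbitrary real linear program into tropical inequalities (Section 4). It is in the spirit of Chubanov's rescaling method.
2. The coefficients of these inequalities occupy only polynomially many scales (Section 5). This is an effective analogue of Abhyankar's inequality for valuations.
3. A procedure discovers the relevant scales and jumps over all the others (Section 6).

## 2. Amplifying a margin

A **witness** is a pair (σ,h), where σ ∈ {+1,−1} and h ∈ (ℝ∪{−∞})ⁿ has at least one finite coordinate. For a fixed witness and a point z ∈ ℝⁿ, define its height, depths and layers by

$$M(z)=\max_i\,(h_i-\sigma z_i),\qquad d_i(z)=M(z)-(h_i-\sigma z_i),\qquad L(z,r)=\{i:d_i(z)\le r\}.$$

The height is 1-Lipschitz, and therefore

$$L(u,r)\subseteq L(z,\;r+2\|u-z\|).\tag{1}$$

An **oracle** answers a query z with a sign vector s ∈ {±1}ⁿ and possibly other data. Each application specifies when a witness **obeys** an answer. We require only this:

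> If (σ,h) obeys the answer at z, then s_i = σ for all i ∈ L(z,1).

The algorithm does not know the witnesses. Its aim is to replace the margin 1 by a large margin r.

It uses two positive weight vectors w = (w⁺,w⁻), and we write w^σ(I) = Σ_{i∈I} w_i^σ. The initial weights w₀ have all entries 1/n, so every set initially has weight at most 1. The integer parameter t counts consecutive halvings of r.

**Procedure Sep(z,r,t,w).**

1. If w_i⁺w_i⁻ > 1 for all i, return the vector with s_i = +1 exactly when w_i⁺ ≤ 1.
2. If r ≤ 1, query the oracle at z and return its sign vector.
3. *(Empty for now. Section 6 inserts a jump here.)*
4. Put η = r/32 and u = z. Perform the following *pass* for τ = +1, and then for τ = −1. Let w[τ] be w with w^τ multiplied by 4/3, and repeat:
   - Compute s = Sep(u,η,0,w[τ]).
   - Put J = {i : s_i = τ and τ(u_i−z_i) < 3r}.
   - If J is empty, end the pass. Otherwise add τη to u_i for each i ∈ J.
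5. Compute p = Sep(u,r/2,t+1,w).
6. For both signs σ, put ŵ_i^σ = (2/3)w_i^σ if p_i = σ, and ŵ_i^σ = 2w_i^σ otherwise. Compute q = Sep(z,r,0,ŵ).
7. Return s, where s_i = sign(u_i−z_i) if |u_i−z_i| > r, and s_i = q_i otherwise.

Each u_i−z_i is always a multiple of η in [−3r,3r]. The two passes therefore make at most 288n+2 subcalls.

A completed call is **correct** if the following holds for every witness (σ,h) that obeys all oracle answers given during the call:

$$w^\sigma\big(L(z,(12+2^t)r)\big)\le1\quad\Longrightarrow\quad\text{the output equals }\sigma\text{ on }L(z,r).\tag{2}$$

**Lemma 4.** A call that returns in step 1 or 2 is correct. A call that returns in step 7 is correct if all its subcalls are correct.

*Proof.* Fix a witness that obeys the answers. Put Λ = L(z,(12+2^t)r), and suppose w^σ(Λ) ≤ 1.

In step 1, every i ∈ Λ has w_i^σ ≤ 1 and hence w_i^{−σ} > 1. Thus s_i = σ. Step 2 is correct by the requirement on the oracle.

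Now consider steps 4–7. By (1), at all times

$$L(u,(6+2^t)r)\subseteq\Lambda.\tag{3}$$

*The pass τ = −σ.* The vector w^σ is unchanged, and L(u,13η) ⊆ Λ. So every subcall outputs σ on L(u,η), and only coordinates of depth greater than η move. Their values h_i−σu_i increase by η. Hence M(u) stays constant during this pass, and no depth increases.

*The pass τ = σ.* Here M(u) cannot increase. At the end of the pass, at least one of the following holds:

- **(A)** M(u) ≤ M(z) − 3r.
- **(B)** w^σ(L(u,13η)) > 3/4.

Indeed, if (B) fails, the last subcall outputs σ at a coordinate i of depth zero. Since J is empty, σ(u_i−z_i) = 3r. This gives (A).

The pass τ = −σ preserves each of (A) and (B). So, whichever pass comes first, the final u satisfies (A) or (B), and M(u) ≤ M(z). For i ∈ L(z,r) we obtain

$$\sigma(u_i-z_i)\ \ge\ M(z)-r-M(u)\ \ge\ -r.\tag{4}$$

In case (A) the middle expression is at least 2r, so step 7 outputs σ at i.

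In case (B), inclusion (3) supplies the hypothesis of (2) for the call in step 5. Thus p equals σ on L(u,r/2). This set contains L(u,13η), so it is a subset of Λ of weight greater than 3/4. Consequently

$$\hat w^\sigma(\Lambda)\le 2-\tfrac43\cdot\tfrac34=1.$$

Since L(z,13r) ⊆ Λ, the vector q equals σ on L(z,r). By (4), step 7 does not replace any of these signs by −σ. ∎

**Lemma 5.** Every query made during Sep(z,r,t,w) lies within distance (6+2^t)r of z.

*Proof.* Use induction. The bounds for steps 4, 5 and 6 are respectively 3r+7η, then 3r+(6+2^{t+1})r/2, and 7r. ∎

A call has at most one subcall with unchanged weights. A **chain** is a maximal sequence of calls linked in this way.

**Lemma 6.** If every chain has at most ℓ calls, then a call with weights w₀ generates (nℓ)^{O(log n)} calls. The recursion depth is O(ℓ log n).

*Proof.* A chain starts at most (288n+3)ℓ other chains. In each of them, every product w_i⁺w_i⁻ has been multiplied by 4/3. These products start at 1/n², so step 1 applies after O(log n) such multiplications. ∎

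Without jumps, an initial margin r ≥ 2 gives chains of length O(log r).

## 3. Contractions and games

**Proof of Theorem 2.** Rescale so that the unit of length is the largest power of two not exceeding δ(1−γ)/18. It now suffices to reach error 18/(1−γ).

At z, the oracle returns s_i = +1 if F_i(z) > z_i, and s_i = −1 otherwise. A witness obeys this answer if s equals σ on L(z,1).

Consider the two witnesses (σ,σx\*). The larger of their heights is ‖x\*−z‖. Each obeys the answer whenever its height M exceeds 1/(1−γ). To see this for σ = +1, note that z ≥ x\*−M**1**, so

$$F(z)\ge F(x^*-M\mathbf 1)\ge x^*-\gamma M\mathbf 1.$$

For i ∈ L(z,1) this gives F_i(z)−z_i ≥ (1−γ)M−1 > 0. The other sign is symmetric.

Suppose ‖x\*−z‖ ≤ 18r, where r > 1/(1−γ) is a power of two. Compute s = Sep(z,r,0,w₀), and replace z by z+(r/2)s. There are two cases for each witness.

- If its height was at least 8r, it had height at least r at all queries, by Lemma 5. It therefore obeyed all answers. By Lemma 4, its height falls by r/2.
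- Otherwise its new height is less than 9r.

After 18 repetitions the error is at most 9r, and we may halve r.

Start with z = 0 and a suitable r = 2^{O(ℓ)}, and stop when r ≤ 1/(1−γ). This takes O(ℓ) top-level calls. All query coordinates are multiples of 1/16 of magnitude 2^{O(ℓ)}. Lemma 6 gives the running time. ∎

**Proof of Corollary 3.** We use Theorems 1 and 2 of [BEGM]. For integer rewards they state that, if 0 < 1−β < 1/(4n^{k+3}W), then a uniformly optimal pure stationary pair for discount factor β is a k-total saddle point. The first theorem gives optimality against pure stationary strategies. The second shows that this suffices against all strategies.

Take β = 1−1/H, where H = 8n^{n+3}W. This covers all k ≤ n.

It also covers k > n, because the k-total reward φ^{(k)} equals φ^{(n)} on every stationary play. Indeed, if some φ^{(j)} with j < n is nonzero, then all values after the first nonzero one are infinite with the same sign [BEGM, Corollary 5]. Otherwise the discounted payoff is O((1−β)ⁿ) as β → 1 [BEGM, Lemma 1]. That payoff is a polynomial of degree less than n divided by 1+β+⋯+β^{q−1}, where q is the cycle length. So it vanishes identically, and all rewards on the play are zero.

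Apply Theorem 2 to the map whose i-th coordinate is the maximum or minimum of r(i,j)+βx_j over the moves from i, according to the owner of i. Its fixed point satisfies ‖x\*‖ ≤ HW. By Cramer's rule, the coordinates of x\* have a common denominator at most (2H)ⁿ. Distinct values r(i,j)+βx_j\* thus differ by at least 1/(H(2H)ⁿ). An approximation within a third of this gap identifies an optimal move at every position. The parameter ℓ is polynomial in n and log W. ∎

## 4. An oracle for linear programming

Let A be a real m×n matrix of rank m, with 1 ≤ m < n. Define the cones

$$P=\ker A\cap\mathbb R^n_{\ge0},\qquad P'=\operatorname{rowspace}(A)\cap\mathbb R^n_{\ge0}.$$

The support of a cone is the union of the supports of its vectors. The Goldman–Tucker theorem says that supp P and supp P′ partition {1,…,n}. We will compute this partition. Section 7 recalls why that solves linear programming.

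The **true witnesses** are (+1, log x) for nonzero x ∈ P, and (−1, log y) for nonzero y ∈ P′. Here log 0 = −∞.

### 4.1 Cuts

A **cut** is a triple (σ,i,c), with c ∈ (ℝ∪{−∞})ⁿ. A witness of sign σ satisfies the cut if

$$h_i\le\max_j\,(c_j+h_j).$$

Witnesses of the other sign satisfy it vacuously.

The **reduced coefficients** at z are c_j(z) = c_j+σ(z_j−z_i). They are 2-Lipschitz in z when finite. For a witness of sign σ with h_i finite, the cut says exactly that

$$d_j(z)\le d_i(z)+c_j(z)\quad\text{for some }j.\tag{5}$$

At z, our oracle will return a sign vector s and, for each i, a cut (−s_i,i,c) with all c_j(z) ≤ −2. A witness **obeys** the answer if it satisfies these n cuts. If it does and s_i ≠ σ, then (5) gives d_i(z) ≥ 2. So the requirement of Section 2 holds.

### 4.2 A bounded tableau

Let A^z = A·diag(2^{z_1},…,2^{z_n}). Perform Gauss–Jordan elimination on A^z row by row, pivoting on an entry of largest absolute value in the current row. This gives a basis B = B(z) and a tableau T = T(z), with rows indexed by B:

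$$T_{kj}=(A_B^{-1}A)_{kj}\,2^{z_j-z_k},\qquad |T_{kj}|\le2^n.\tag{6}$$

The bound holds because a newly normalized row has norm 1, and each later pivot at most doubles its norm. The elimination can be performed on A itself: in the current row a, choose the pivot maximizing log|a_j|+z_j.

A **ratio** is a number |det A_{B′}|/|det A_{B″}|, where B′ and B″ are bases. Inverses of ratios are ratios. By Cramer's rule, every nonzero |(A_B^{-1}A)_{kj}| is a ratio.

Let G(z,θ) be the graph on {1,…,n} with an edge {k,j} whenever k ∈ B, j ∉ B and |T_{kj}| ≥ θ. Set

$$\alpha=\frac1{32n},\qquad K=64n^2,\qquad \varepsilon=\frac{\alpha}{nK}=\frac1{2048n^4}.$$

Note that log(1/ε) ≤ 8n. The components of G(z,ε) are the **clusters** at z.

### 4.3 The signs

**Lemma 7.** For every subspace U ⊆ ℝⁿ there are f ∈ U and g ∈ U^⊥ with all entries in [−α,K] and with f_j+g_j ≥ 1 for all j.

*Proof.* Maximize Σ_j (ln(f_j+α)−αf_j) over f ∈ U with all f_j > −α. Each summand is bounded above and tends to −∞ at both ends of its domain, so the maximum is attained. At the maximum, the gradient g_j = 1/(f_j+α)−α lies in U^⊥.

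The positive numbers p_j = f_j+α and q_j = g_j+α have product 1. Hence f_j+g_j ≥ 2−2α ≥ 1. Finally, ⟨f,g⟩ = 0 gives Σ_j(p_j+q_j) = n/α+nα ≤ K. ∎

Round the entries of T toward zero to multiples of ε, obtaining T′. The identity columns are unchanged, and entries joining different clusters become zero.

For U = ker T′, the conditions of Lemma 7 form a feasible rational linear system with poly(n) bits. Solve it in poly(n) steps by Khachiyan's algorithm. Put s_i = +1 if f_i ≥ 1/2. Otherwise put s_i = −1, in which case g_i > 1/2.

### 4.4 The cuts

Fix i, and let C be its cluster. Put θ_j = 1 for j ∈ C. Define a vector a and the remaining θ_j as follows, taking empty maxima to be zero.

If s_i = −1, let T_k denote row k of T and put

$$a=\sum_{k\in B\cap C}g_kT_k\in\operatorname{rowspace}(A^z),\qquad \theta_j=\varepsilon^{-1}\max_{k\in B\cap C}|T_{kj}|\quad(j\notin C).$$

If s_i = +1, let **e**_l denote the unit vectors and put

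$$a=\sum_{l\in C\setminus B}f_l\Big(\mathbf e_l-\sum_{k\in B}T_{kl}\mathbf e_k\Big)\in\ker A^z,\qquad \theta_j=\varepsilon^{-1}\max_{l\in C\setminus B}|T_{jl}|\quad(j\in B\setminus C),$$

with θ_j = 0 for j ∉ B∪C.

In both cases 0 ≤ θ_j ≤ 1. The oracle returns the cut (−s_i,i,c) whose reduced coefficients at z are

$$c_j(z)=-2+\log\theta_j.\tag{7}$$

The vector a is used only in the analysis.

**Lemma 8.** Every true witness satisfies this cut. Each finite c_j is within 8n² of the logarithm of a product of at most n ratios.

*Proof.* On C, the vector a differs from g (in the first case) or f (in the second) by at most nKε = α per coordinate. Outside C we have |a_j| ≤ αθ_j. Hence a_i ≥ 1/4, and a_j ≥ −2αθ_j for all j. Every nonnegative vector ξ orthogonal to a therefore satisfies

$$\xi_i\le 8\alpha n\max_j\theta_j\xi_j=\tfrac14\max_j\theta_j\xi_j.$$

In the first case apply this to ξ_j = x_j2^{−z_j}, for x ∈ P. In the second apply it to ξ_j = y_j2^{z_j}, for y ∈ P′. Taking logarithms proves the first claim.

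On an edge {k,l} of G(z,ε), the number log|T_{kl}| has absolute value at most 8n. By (6), z_l−z_k is then within 8n of the logarithm of a ratio. Summing along a path, any difference of two z-coordinates in C is within 8n(n−1) of the logarithm of a product of at most n−1 ratios. This proves the second claim for j ∈ C.

For j ∉ C with θ_j > 0, substitute (6) into (7). The coordinate z_j cancels, leaving

$$c_j=-2+\log(1/\varepsilon)+\log(\text{a ratio})\pm(z_i-z_k)$$

for some k ∈ C. The claim follows. ∎

### 4.5 Stability of blocks

**Lemma 9.** Partition {1,…,n} into blocks. Suppose all entries of T(z) joining different blocks have absolute value at most 2^{−Γ}. Let ‖u−z‖ ≤ Δ, and suppose Γ′ = Γ−2nΔ−4n² is positive. Then all entries of T(u) joining different blocks have absolute value at most 2^{−Γ′}.

*Proof.* For an m-set B′, write μ_z(B′) = |det A^z_{B′}|. Call B′ *balanced* if it has as many elements in each block as B(z) does.

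Expanding determinants of the tableaux and using (6) gives

$$\mu_z(B')\le2^{2n^2}\mu_z(B(z)),\qquad \mu_u(B')\le2^{2n^2}\mu_u(B(u)).$$

If B′ is unbalanced, every term in the first expansion contains an entry joining different blocks. The first bound then improves by a factor 2^{−Γ}. Moving from z to u changes each minor by a factor between 2^{−nΔ} and 2^{nΔ}. So every unbalanced B′ satisfies

$$\mu_u(B')\le 2^{2n^2-\Gamma+2n\Delta}\mu_u(B(z))\le2^{-\Gamma'}\mu_u(B(u)).$$

In particular, B(u) is balanced. Exchanging one of its elements for a nonbasic element of another block gives an unbalanced set. Cramer's rule finishes the proof. ∎

## 5. There are only polynomially many scales

Call a real number **tame** if it is within 8n² of the logarithm of a product of at most 2n ratios. Negatives of tame numbers are tame.

Tame numbers have no upper bound in terms of n. Nevertheless, they occupy few scales.

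**Lemma 10.** Fix A. Let 𝓔 be a set of tame numbers, all at least 1/n, any two of which differ by a factor greater than 2. Then |𝓔| = O(n⁴ log n), with an absolute implied constant.

*Proof.* Put ν = mn and k = ν+2. Let E be the least power of two exceeding 3n³k(2n²k)^ν. Then log E = O(n² log n).

Only O(log n) elements of 𝓔 are below 16n². Every other element e has an associated product of ratios whose logarithm lies in [e/2,3e/2]. Suppose there are at least k(log E+2) such elements. Taking every (log E+2)-th one gives products ξ₁,…,ξ_k whose logarithms satisfy

$$\lambda_1\ge1,\qquad\lambda_{j+1}\ge E\lambda_j.\tag{8}$$

Write ξ_j = p_j(A)/q_j(A), where p_j and q_j are, up to sign, products of at most 2n determinants. They are integer polynomials in ν variables. Their degrees are at most 2n², and the absolute values of the coefficients of each sum to at most 2^{2n³}.

For a ∈ {0,…,E−1}^k, form the polynomial

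$$F_a=\prod_{j=1}^k p_j^{a_j}q_j^{E-1-a_j}.$$

There are 2^{E^k} subsets of this indexed family. Their sums all use monomials from a fixed set of size at most (2n²kE)^ν. Each coefficient of a sum has absolute value at most E^k2^{2n³kE}, so it has at most 2^{3n³kE} possible values. The logarithm of the number of possible sums is thus at most

$$3n^3k(2n^2k)^\nu E^{\nu+1}<E^k.$$

Two different subsets therefore have the same sum. Subtract these sums, evaluate at A, and divide by Π_j q_j(A)^{E−1}. We obtain a nontrivial relation

$$\sum_a\epsilon_a\,2^{a_1\lambda_1+\dots+a_k\lambda_k}=0,\qquad\epsilon_a\in\{-1,0,1\}.$$

If j is the last position where a and a′ differ, then by (8) their exponents differ by at least

$$\lambda_j-(E-1)\sum_{l<j}\lambda_l\ \ge\ \lambda_1\ \ge\ 1.$$

So the largest nonzero term in the relation exceeds, in absolute value, all the others combined. This is a contradiction. ∎

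## 6. Jumping over scales

We do not know the scales in Lemma 10, since there are exponentially many minors. The algorithm keeps a list of the scales it has met and skips the others. If a cut shows that a skip was unjustified, the algorithm records a new scale and starts again.

### 6.1 The algorithm

Let Q be the least power of two with Q ≥ 64n, and put t\* = (3n+2) log Q. Maintain a global list 𝓡, initially {1}. To **restart with e** means to add 2ne to 𝓡, abandon all active calls, and begin a new run.

**A run.** Put ρ = max 𝓡 and compute Sep(0,ρ,0,w₀). If the oracle produces a cut with a finite coefficient c_j < −ρ/n, restart with e = −c_j. If the run finishes, output its sign vector.

Step 3 of Sep is now as follows.

**Step 3 (jump).** If t = t\*, do the following.

- **(J1)** Choose R ∈ {Qr, Q⁴r, …, Q^{3n−2}r} such that G(z,2^{−R}) and G(z,2^{−Q³R}) have the same components. Call these components *blocks*.
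- **(J2)** Choose a spanning forest of G(z,2^{−R}), with a root in each block. Define v by setting v_i = z_i at the roots and

  $$v_j-v_k=-\log|(A_B^{-1}A)_{kj}|$$

  on every forest edge, where B = B(z), k ∈ B and j ∉ B.
- **(J3)** Let ρ be the largest element of 𝓡 with ρ ≤ Q³R. Compute and return Sep(v,ρ,0,w). If ρ < QR, inspect every cut produced during this subcall. As soon as a coefficient satisfies

  $$\rho/n<-c_j(v)\le Q^2R,\tag{9}$$

  restart with e = −c_j(v).

The choice in (J1) is possible because there are n candidates and the number of components can drop at most n−1 times. The choice in (J3) is possible because r > 1 and 1 ∈ 𝓡. Every added element exceeds 2ρ, so all elements of 𝓡 are at least 1.

Along a forest edge, z−v changes by log|T(z)_{kj}|, which lies in [−R,n]. Since R ≥ n, we have

$$\|v-z\|\le nR.\tag{10}$$

Also, by the choice of t\*,

$$14\,Q^3R\le Q^{3n+2}r=2^{t^*}r.\tag{11}$$

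**Chain lengths.** A chain starts with t = 0. After t\* halvings it jumps to a margin in 𝓡 and resets t to zero. By (11), the new margin is strictly smaller than the margin 2^{t\*}r before those halvings. Hence

$$\text{every chain has at most }(|\mathcal R|+1)(t^*+1)\text{ calls.}\tag{12}$$

In particular, each run ends, either by finishing or by restarting.

**Query locations.** Lemma 5 remains true, including for abandoned calls. In the new case of its induction, queries lie within nR+7ρ ≤ 2^{t\*}r of z.

### 6.2 Few restarts

**Lemma 11.** There are O(n⁴ log n) restarts.

*Proof.* We verify the hypotheses of Lemma 10 for the restart values e. Each satisfies e > ρ/n ≥ 1/n.

*Separation.* Suppose an earlier value e′ lay in [e/2,2e]. Then 𝓡 would already contain 2ne′ ∈ [ne,4ne], which exceeds ρ. At the top level this contradicts ρ = max 𝓡. In a jump we also have 4ne ≤ 4nQ²R ≤ Q³R, which contradicts the choice of ρ in (J3).

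*Tameness.* At the top level, e is tame by Lemma 8. Suppose instead that (9) holds for a cut (σ,i,c) produced at a query u. Lemma 5 gives ‖u−v‖ ≤ 7ρ < 7QR, and so ‖u−z‖ ≤ 8QR.

Apply Lemma 9 to the blocks of (J1), with Γ = Q³R and Δ = 8QR. We have

$$\Gamma'=Q^3R-16nQR-4n^2\ge Q^3R/2>8n.$$

Thus every cluster at u lies within one block. If i and j were in different blocks, (7) would give

$$c_j(v)\le c_j(u)+14QR\le 8n-Q^3R/2+14QR<-Q^2R,$$

contrary to (9).

So i and j lie in the same block. By (J2), v_j−v_i is the logarithm of a product of at most n−1 ratios. Together with Lemma 8, this shows that c_j(v) = c_j+σ(v_j−v_i) is tame. ∎

By Lemma 11, (12) and Lemma 6, all runs together make n^{O(log n)} calls, and the recursion depth is polynomial in n.

### 6.3 Correctness

A jump may use a margin far smaller than the one requested. To justify it, we compress the witness. The compressed witness need not come from a vector of P or P′. It only has to satisfy the cuts actually produced, which is all that (2) requires.

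**Lemma 12 (compression).** Fix a witness (σ,h), a family of cuts, a point v and ρ > 0. Let I = L(v,D), where 0 ≤ D < ∞. Suppose that for every cut (σ,i,c) in the family with i ∈ I, there is j ∈ I such that

$$d_j(v)\le d_i(v)+c_j(v)\qquad\text{and}\qquad c_j(v)\ge-\rho/n.$$

Then some witness (σ,ĥ) satisfies all the cuts, has finite coordinates exactly on I, and has depth at most ρ at v on all of I.

*Proof.* Write d_i = d_i(v). For x ≥ 0, let φ(x) be the length of

$$[0,x]\cap\bigcup_{j\in I}[d_j,\;d_j+\rho/n].$$

The function φ is nondecreasing and 1-Lipschitz, with φ(0) = 0 and φ ≤ ρ. Put ĥ_i = σv_i−φ(d_i) on I, and ĥ_i = −∞ elsewhere. Since I contains a coordinate of depth zero, the new depths on I are φ(d_i).

Cuts of the other sign, and cuts with i ∉ I, hold trivially. For any remaining cut, take j as in the hypothesis and put κ = c_j(v). By (5), it suffices to show that φ(d_j) ≤ φ(d_i)+κ.

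If κ ≥ 0, this follows from monotonicity and the Lipschitz property. If κ < 0, then d_i ≥ d_j+|κ|, and φ has slope 1 on [d_j,d_j+|κ|]. Hence φ(d_i) ≥ φ(d_j)+|κ|. ∎

**Lemma 13.** In a run that finishes, every call is correct.

*Proof.* Use induction on the recursion tree. By Lemma 4, only jumps remain to be checked.

Fix a witness that obeys the answers given during a jump and satisfies the hypothesis of (2). By (1), (10) and (11),

$$L(z,r)\subseteq L(v,QR),\qquad w^\sigma\big(L(v,13Q^3R)\big)\le1.\tag{13}$$

If ρ ≥ QR, the result follows from (13) and the correctness of Sep(v,ρ,0,w), since ρ ≤ Q³R.

Suppose ρ < QR. Every cut of the subcall was produced within distance 7ρ of v, and had negative reduced coefficients there. So all its coefficients satisfy c_j(v) < 14QR.

Consider the n disjoint intervals (D, D+14QR], where D = (1+14l)QR and 0 ≤ l < n. At most n−1 coordinates have positive depth at v, so one of these intervals contains no depth. Fix its D, and put I = L(v,D). Then QR ≤ D ≤ Q²R. By (13), I contains L(z,r) and has weight at most 1.

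Take a cut (σ,i,c) of the subcall with i ∈ I, and take j as in (5) at the point v. Then:

- We have d_j(v) < D+14QR, so j ∈ I.
- We have c_j(v) ≥ −d_i(v) ≥ −Q²R. Since (9) never occurred, c_j(v) ≥ −ρ/n.

Lemma 12 now gives a witness that obeys all answers of the subcall. Its layers at v of widths ρ and 13ρ both equal I. Correctness of the subcall, applied to this witness, shows that the output is σ on I. ∎

**Proposition 14.** The algorithm outputs +1 on supp P and −1 on supp P′.

*Proof.* Consider the final run, with ρ = max 𝓡, and any true witness (σ,h). It satisfies all cuts by Lemma 8. Since there was no restart, every finite cut coefficient is at least −ρ/n.

Apply Lemma 12 with v = 0 and with I the set of all finite coordinates of h. Every set has w₀-weight at most 1. By Lemma 13, applied to the compressed witness, the output equals σ on I. ∎

## 7. Proof of Theorem 1

### 7.1 Removing logarithms

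Store every coordinate of a point, every margin and every finite cut coefficient as a pair (ξ,k), representing 2^{−k} log ξ. Here ξ > 0 is a real number and k ≥ 0 is an integer. For example, 0 is (1,0), 1 is (2,0), and log|a| is (|a|,0).

Two pairs can be brought to a common k by repeated squaring. Addition, subtraction and comparison of the represented numbers then become multiplication, division and comparison of their first entries. Halving increases k by one. Multiplication by an integer is done by binary powering.

These are the only operations the algorithm applies to such numbers. In particular:

- The basis B(z), the graphs G, the point v and the coefficients (7) are computed from the numbers log|(A_B^{-1}A)_{kj}| and the coordinates of z.
- An entry of T′ is found by binary search, comparing log|T_{kj}| with log(lε) for integers 1 ≤ l ≤ 2ⁿ/ε. Its sign is that of (A_B^{-1}A)_{kj}.
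- This search produces the bits of T′, so Khachiyan's algorithm can be simulated bit by bit.

The matrices A^z and T themselves are never formed.

The largest exponent k increases by at most 5 from a call to a subcall, and subcalls return only signs. A restart passes just one number to the next run. The recursion depth and the number of runs are polynomial, so k is always bounded by a polynomial in n.

Each call therefore costs poly(n) operations apart from its subcalls. This includes checking new cuts against all active jumps. We have proved that **the partition (supp P, supp P′) can be computed in n^{O(log n)} operations.**

### 7.2 From the partition to an optimal solution

To test whether Hx = b, x ≥ 0 is feasible, let A consist of a maximal independent set of rows of [H | −b]. The system is feasible exactly when the last index belongs to supp P. The cases of rank zero and full column rank are immediate.

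To find a solution of a feasible system, examine the columns of H in turn and delete each one whose removal preserves feasibility. The remaining columns form a minimal feasible support, so they are linearly independent. Gaussian elimination gives the solution.

For a general linear program, first test primal feasibility. Then solve the system consisting of the primal constraints, the dual constraints and equality of the two objectives. By duality, a solution gives an optimum. If the primal is feasible and this system is not, the program is unbounded.

In standard form these systems have O(N) rows and columns. Thus O(N) partition computations suffice, for a total of N^{O(log N)} operations.

### 7.3 Bit lengths for rational input

Clear denominators, so that A is integral, and let λ = log max|A_{ij}|.

A call computes the arguments of its subcalls from its own arguments, A and 𝓡 in poly(n) operations. The same bound holds for computing a new element of 𝓡 from the data of the active calls. Since the recursion depth and the number of runs are polynomial, every stored number is given by an arithmetic circuit in the entries of A of depth at most π(n), for a fixed polynomial π. Its bit length is therefore O(2^{π(n)}(λ+1)).

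Starting from 2, square at most π(n) times, stopping as soon as the result is at least max|A_{ij}|. There are two cases.

**The maximum is not reached.** Then λ > 2^{π(n)}. The algorithm above uses numbers of O(λ²) bits, as required.

**The maximum is reached.** We obtain λ′ with λ ≤ λ′ ≤ max(1,2λ) and λ′ ≤ 2^{π(n)}. Let r be the least power of two with r ≥ n²+nλ′. Run Sep(0,r,0,w₀) without jumps or restarts.

Every index of supp P or supp P′ lies in the support of an extreme ray of that cone. Up to a common factor, the nonzero entries of such a ray are absolute values of maximal minors of A, and so lie in [1,2^r]. The corresponding true witness has its whole support in L(0,r). By Lemmas 4 and 8, the output is the required partition.

Chains have length O(log r) = poly(n), so the operation count is again n^{O(log n)}. Query coordinates are multiples of 1/16 of magnitude at most 7r. Store them as ordinary rationals, and convert z_i to the pair (2^{16z_i},4) when calling the oracle. This takes poly(n) operations and O(r) bits.

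The entries arising in Gaussian elimination are quotients of minors. Hence all numbers used by the oracle, and by the reduction in Section 7.2, have polynomial bit length. This completes the proof of Theorem 1. ∎

## Results used without proof

Besides standard linear algebra, linear programming duality and Shapley's fixed-point characterization of discounted games, the proofs use the following.

- **[BEGM]** E. Boros, K. Elbassioni, V. Gurvich and K. Makino, *A nested family of k-total effective rewards for positional games*, arXiv, 2014. It is used only for Corollary 3.
- A. J. Goldman and A. W. Tucker, *Theory of linear programming*, in *Linear Inequalities and Related Systems*, 1956. It gives the support partition stated in Section 4.
- L. G. Khachiyan, *A polynomial algorithm in linear programming*, Doklady Akad. Nauk SSSR 244, 1979. It shows that a feasible rational system of linear inequalities can be solved in time polynomial in its bit length.
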